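\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\hR}{\mathfrak{h}_{\mathbb{R}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\id}{id}
\title{The Plancherel theorem for Hermitian quantum groups.}
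\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be a simple Lie group of Hermitian type and let $0<q<1$. The square
integrable sections of an arbitrary homogeneous vector bundle on the
associated quantum bounded symmetric domain are decomposed into irreducible
unitary representations of $\U_q(\g)$. Every irreducible Harish-Chandra module
of $G$ has a $q$-deformation with the same $K$-types. The quantum Plancherel
measure is the image under this deformation of Harish-Chandra's measure,
multiplied by a Gaussian and by the quotient of the quantum and the classical
Weyl dimension formula. As a consequence we obtain the quantum discrete series
and its formal degrees.
\end{abstract}

\maketitle

{\bf Contents.}
\begin{enumerate}
\item[{\S 1}] Introduction.
\item[{\S 2}] Vector bundles on quantum bounded symmetric domains.
\item[{\S 3}] Invariant operators and their radial parts.
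\item[{\S 4}] An inversion formula for $q=1$.
\item[{\S 5}] The $q$-deformation of a Harish-Chandra module.
\item[{\S 6}] The Plancherel theorem for $0<q<1$.
\item[{\S 7}] Appendix.
\end{enumerate}

\section{Introduction}

This paper establishes a $q$-analogue of Harish-Chandra's Plancherel theorem
for the real forms of Hermitian type, in arbitrary rank.

Harmonic analysis on $\U_q(\mathfrak{su}(1,1))$ is well understood. The
spherical Plancherel measure was found in \cite{VK} and \cite{KMU}. The
Askey-Wilson functions occur as matrix coefficients of the principal series,
see Koelink and Stokman \cite{KS} and Stokman \cite{St}, and the regular
representation of the corresponding locally compact quantum group was
decomposed in \cite{GKK}. These results rest on explicit second order
$q$-difference operators.

In higher rank, natural Hilbert spaces are provided by the quantum bounded
symmetric domains of Sinel'shchikov and Vaksman \cite{SV}, \cite{V}. The lack
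of a Plancherel formula for them is pointed out in \cite{BSV}. One obstacle is
that the usual construction of the principal series by induction is not
available; the spherical principal series is obtained in \cite{BSV} by other
means. The closest earlier result known to us is due to Bershtein and Kolisnyk
\cite{B-K}, who found the radial part of the Plancherel measure for scalar
functions on the quantum matrix ball of $\mathrm{SU}(n,n)$. For complex
semisimple quantum groups, where induction is available, see \cite{VY2}.

We treat all irreducible domains, including the two exceptional ones, and all
homogeneous vector bundles. Let $G/K$ be the domain. To an irreducible
Harish-Chandra module $\pi$ of $G$ with infinitesimal character $\xi_\pi$ we
attach a semisimple $\U_q(\g)$-module $\pi_q$ with the same $K$-types. Let
$\mu$ be the Plancherel measure of $G$. Our main result, Theorem \ref{main},
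says that the quantum Plancherel measure is the image of
\begin{equation}\label{intro}
q^{-(\xi_\pi,\xi_\pi)-(\rho,\rho)}\prod_{\alpha>0}
\frac{q^{-(\xi_\pi,\alpha)}-q^{(\xi_\pi,\alpha)}}{(\xi_\pi,\alpha)}\,d\mu(\pi)
\end{equation}
under $\pi\mapsto\pi_q$. The measure \eqref{intro} changes sign. The map
$\pi\mapsto\pi_q$ wraps each tempered series around a compact torus, and the
image is positive. On the discrete series the formula gives the quantum formal
degrees, for all Harish-Chandra parameters (Corollary \ref{discrete}).

We do not diagonalize any difference operator. The invariant operators on a
bundle are partial traces of the double braiding, and their vacuum expectation
values can be computed. Their radial parts on the maximal torus are difference
operators which act on a Gaussian by multiplication with a character of $K$.
This use of radial parts and of the ribbon element follows Etingof and Kirillov
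\cite{EK1}, \cite{EK2}. On the classical side we express integrals against
$\mu$ in terms of radial parts, by Flensted-Jensen's reduction to the complex
group \cite{FJ}. Drinfeld's isomorphism \cite{D} matches the two radial parts
as formal power series at $q=1$. The remaining work is to show that the
resulting identity converges and continues to all $0<q<1$.

The Plancherel theorem holds for every $0<q<1$. We prove that a given $\pi_q$
is irreducible only for $q$ outside a countable set; at an exceptional value of
$q$, if there is one, the measure counts each irreducible summand. We do not
construct a locally compact quantum group, and we do not treat the case $|q|=1$
of \cite{St}.

\section{Vector bundles on quantum bounded symmetric domains}

\subsection{The real form.}
Let $\g$ be a complex simple Lie algebra of rank $n$, with Cartan subalgebra
$\mathfrak h$, simple roots $\alpha_i$, weight lattice $P$, Weyl group $W$ and
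Weyl vector $\rho$. We identify $\mathfrak h$ with its dual by the invariant
bilinear form for which long roots have squared length two, and write $\hR$ for
the real span of the roots. Fix a simple root $\alpha_0$ which has coefficient
one in the highest root, and let $\omega$ be its fundamental weight. The
centralizer $\kk$ of $\omega$ gives a decomposition
$\g=\kk\oplus\mathfrak p$. We use a subscript $c$ for the objects attached to
$\kk$. The vector $\rho_n=\rho-\rho_c$ is a multiple of $\omega$. We put
\[D(Y)=\prod_{\alpha>0}\bigl(e^{(\alpha,Y)/2}-e^{-(\alpha,Y)/2}\bigr),\qquad
\varpi(Y)=\prod_{\alpha>0}(\alpha,Y),\qquad \ch_V(Y)=\tr_V(e^Y).
\]

Let $G_\C$ be simply connected, and let $G\subset G_\C$ be the real form with
Cartan decomposition $\kk_0\oplus\mathfrak p_0$, maximal compact subgroup $K$
and real rank $r$. Every irreducible bounded symmetric domain is of the form
$G/K$. Elements of $\widehat K$ are identified with their highest weights.

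Fix $q=e^{-s}$ with $s>0$. The algebra $\U=\U_q(\g)$ is generated by $E_i,F_i$
and $K_\lambda$ ($\lambda\in P$), with the relations of \cite{J}. With
$K_i=K_{\alpha_i}$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$ we have
\[[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\quad
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\quad
\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.
\]
The real form is encoded by the $*$-structure
\[K_\lambda^*=K_\lambda,\qquad E_0^*=-K_0F_0,\qquad E_i^*=K_iF_i\quad(i\neq0),
\]
where $K_0$ stands for $K_{\alpha_0}$. Let $\K=\U_q(\kk)$ be generated by all
$K_\lambda$ and by the $E_i,F_i$ with $i\neq0$, and let $\U^K$ be its commutant
in $\U$. The finite dimensional irreducible $\K$-modules with weights in $P$
are labelled by $\widehat K$. A {\it $(\U,K)$-module} is a $\U$-module $X$
which is a direct sum of such $\K$-modules. We write $X^\tau=\Hom_\K(\tau,X)$
and identify it with the space of $\K$-highest weight vectors of weight $\tau$.
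The same notation is used for $(\g,K)$-modules. We call $X$ {\it admissible} if
all $X^\tau$ are finite dimensional, and {\it unitary} if it is a
$*$-representation for some inner product.

\subsection{The space of sections.}
For real $a,b$, let $\U(a,b)$ be the $*$-algebra obtained from $\U$ by changing
one relation to
\[[E_0,F_0]=\frac{bK_0-aK_0^{-1}}{q-q^{-1}}.
\]
These algebras are studied by De Commer \cite{DC}. They have triangular
decompositions, their Borel subalgebras do not depend on $a,b$, and the
formulas for $\Delta$ define $*$-homomorphisms
$\U(a,c)\rightarrow\U(a,b)\otimes\U(b,c)$.

Let $\PP_u^+$ be the universal $\U(1,u)$-module generated by a $\K$-invariant
vector $1$ with $F_01=0$. Let $\PP^-_u$ be the universal $\U(u,1)$-module
generated by a $\K$-invariant vector $1$ with $E_01=0$. The underlying
$\K$-modules do not depend on $u$, and the generators act by operators which
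are polynomial in $u$. Each of the two modules has a unique invariant Hermitian
form with $\langle1,1\rangle=1$. Letting $E_0$ and $F_0$ act by zero makes
$\tau\in\widehat K$ a $*$-representation of $\U(0,0)$. Hence
\[\Gamma_\tau=\PP_0^+\otimes\tau\otimes\PP_0^-
\]
is a module over $\U=\U(1,1)$, and the product form on it is invariant. We put
$e_\tau=1\otimes v_\tau\otimes1$, with $v_\tau$ a highest weight vector of norm
one.

\begin{lem}\label{positive}
The form on $\Gamma_\tau$ is positive semidefinite, and $\Gamma_\tau=\U e_\tau$.
\end{lem}
\begin{proof}
Let $u=q^{2\ell}$. The one dimensional space $\C_\ell$ of weight $\ell\omega$
is a $*$-representation of $\U(u,1)$, and
\begin{equation}\label{Verma}
X_\ell=\PP_u^+\otimes\C_\ell
\end{equation}
is the generalized Verma module of $\U$ with lowest weight $\ell\omega$. By the
quantum Casimir operator, a further lowest weight $\ell\omega+\beta$ must
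satisfy $2\ell(\omega,\beta)=(2\rho-\beta,\beta)\leq(\rho,\rho)$. So for large
$\ell$ the module is irreducible for all $q\in(0,1]$. The Gram matrix of the
monomials in the $E_i$ of a given weight is then continuous in $q\in(0,1]$ and
has constant rank. It is positive semidefinite at $q=1$, where $X_\ell$ is a
holomorphic discrete series module, and hence for all $q$. Letting
$\ell\rightarrow\infty$ proves positivity on $\PP_0^+$. The argument for
$\PP_0^-$ is the same.

By induction on the height of the weight in the first factor, the $E_i$
generate $\PP^+_0\otimes\tau\otimes1$ from $1\otimes\tau\otimes1$. By induction
in the third factor, the $F_i$ then generate $\Gamma_\tau$.
\end{proof}

\begin{defi}
The space $L^2_q(\tau)$ of square integrable sections of the bundle with fibre
$\tau$ is the separated completion of $\Gamma_\tau$.
\end{defi}

\begin{rema}
For trivial $\tau$ this is the space $L^2(d\nu)_q$ of \cite{V}. There the
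finite functions are spanned by the elements $af_0b$, where $a$ is a
holomorphic polynomial, $b$ is an antiholomorphic polynomial and $f_0$ is a
cyclic $\K$-invariant vector. Different bidegrees are orthogonal. The formulas
for the action on $f_0$ (see e.g. \cite[\S2.2]{B-K}) show that $E_0F_0f_0$ has
component $(q-q^{-1})^{-1}f_0$ in bidegree $(0,0)$. By the Leibniz rule, the
compressions of the generators to the span of the $af_0$ therefore satisfy the
relations of $\U(1,0)$. It follows that $f_0$ and $e_\tau$ define the same
state on $\U$. The form on $\Gamma_\tau$ is also a parabolic version of
Lusztig's form on the modified quantum group \cite[Ch. 26]{L}.
\end{rema}

\section{Invariant operators and their radial parts}

Put $N_\tau=\U\otimes_\K\tau$ and $n_\tau=1\otimes v_\tau$. This is a
projective $(\U,K)$-module with $\Hom_\U(N_\tau,X)=X^\tau$, and it maps onto
$\Gamma_\tau$. For a finite subset $F\subset\widehat K$, the {\it Hecke algebra}
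\[\HH_F=\End_\U\Bigl(\bigoplus_{\tau\in F}N_\tau\Bigr)^{\mathrm{op}}
\]
acts on $X^F=\bigoplus_{\tau\in F}X^\tau$. As for any finitely generated
projective object, $X\mapsto X^F$ is a bijection from the irreducible
$(\U,K)$-modules with $X^F\neq0$ to the irreducible $\HH_F$-modules. We write
$\HH_\tau$ if $F=\{\tau\}$. The algebra $\U^K$ acts on $X^\tau$ through
$\HH_\tau$.

The universal $R$-matrix has the form $R=\bigl(\sum_\beta R_\beta\bigr)q^{-t}$.
Here $q^{-t}$ multiplies a tensor of weight $(\lambda,\lambda')$ by
$q^{-(\lambda,\lambda')}$, $R_0=1$, the first leg of $R_\beta$ is a polynomial
of weight $\beta$ in the $E_i$, and the second leg is a polynomial of weight
$-\beta$ in the $F_i$. The identities
\begin{equation}\label{hexagon}
(\Delta\otimes\id)R=R_{13}R_{23},\qquad(\id\otimes\Delta)R=R_{13}R_{12}
\end{equation}
involve only the Borel subalgebras, so they apply to modules over all
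$\U(a,b)$.

The letter $V$ will denote a finite dimensional irreducible $\U$-module with
weights in $P$. For a module $X$ with lowest weight $\lambda$ put
$C_X=(\lambda,\lambda-2\rho)$, and for $\sigma\in\widehat K$ put
$C_\sigma=(\sigma,\sigma+2\rho_c)$. The double braiding $\B=R_{21}R$ commutes
with $\Delta(\U)$. By Drinfeld's formula \cite{D}, it preserves every submodule
of $X\otimes V$ and acts on a lowest weight subquotient $X'$ by
\begin{equation}\label{ribbon}
q^{C_X+C_V-C_{X'}}.
\end{equation}
For $f\in\End(V)$ we define
\[\Omega_{V,f}=(\id\otimes\tr_V)\bigl(\B\,(1\otimes fK_{-2\rho})\bigr)\in\U.
\]
If $f$ commutes with $\K$, then $\Omega_{V,f}\in\U^K$. The elements
$\Omega_V=\Omega_{V,1}$ span a central subalgebra $Z$, isomorphic to the
complexified representation ring of $G_\C$. It acts on a module of highest
weight $\xi-\rho$ by the character
\[\chi_\xi(\Omega_V)=\ch_V(2s\xi).
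\]
We have $\Omega_V^*=\Omega_V$. Indeed, on elements of weight zero $*$ agrees
with the compact $*$-structure, and $\Omega_V$ acts by a real scalar on every
finite dimensional irreducible module.

\begin{lem}\label{span}
The images of the $\Omega_{V,f}$ with $f\in\End_\K(V)$ span $\HH_\tau$.
\end{lem}
\begin{proof}
The $\Omega_{V,f}$ with arbitrary $V$ and $f$ span a subalgebra $\mathcal A$ of
$\U$, the reflection equation algebra, see e.g. \cite{VY1}. Let $v\in V$ be a
lowest weight vector of weight $-\lambda$. The diagonal coefficient of $\B$ at
$v$ is $K_{2\lambda}$. If $E_iv\neq0$, the two coefficients between $v$ and
$E_iv$ are nonzero multiples of $E_iK_\eta$ and $F_iK_{\eta'}$ for some
$\eta,\eta'\in P$. Hence $\U=\sum_\eta\mathcal AK_\eta$. The $K_{2\lambda}$
with $\lambda$ dominant separate the weights of $\tau$, so each $K_\eta$ acts
on $\tau$ as a polynomial in them. Since $\K\rightarrow\End(\tau)$ is onto, it
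follows that
\[\bigoplus_V\End(V)\rightarrow\Hom_\C(\tau,N_\tau),\qquad
f\mapsto\Omega_{V,f}|_\tau
\]
is onto. This is a morphism of semisimple $\K$-modules, because it is adjoint
to the $\K$-linear maps $\tau\otimes V\otimes V^*\rightarrow N_\tau$ given by
$\B$ followed by evaluation. So it is onto on $\K$-invariants.
\end{proof}

In particular, the {\it characters} $(y,\tau)\mapsto\tr(y|X^\tau)$ on
$\U^K\times\widehat K$ of inequivalent irreducible admissible modules are
linearly independent.

\begin{prop}\label{vacuum}
Let $f\in\End_\K(V)$ and put $f_\sigma=\tr(f|V^\sigma)$. Then
\[\langle\Omega_{V,f}e_\tau,e_\tau\rangle=\sum_{\sigma\in\widehat K}
f_\sigma\,q^{C_V-C_\sigma}\ch_\sigma\bigl(2s(\tau+\rho_c)\bigr).
\]
\end{prop}
\begin{proof}
Let $B_u$ be the operator $R_{21}R$ on $\PP_u^+\otimes V$. On each weight space
it is polynomial in $u$. Let $T\in\End(V)$ be the compression of $B_0$ to
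$1\otimes V$. By \eqref{hexagon}, $\B$ acts on $\Gamma_\tau\otimes V$ as
$R_{43}R_{42}R_{41}R_{14}R_{24}R_{34}$. The second and third factor of $e_\tau$
are killed by all $E_i$, and are orthogonal to the images of all $F_i$. Hence
the compression of $\B$ to $e_\tau\otimes V$ is $K_{-\tau}TK_{-\tau}$. It thus
suffices to show that $T$ acts on the $\sigma$-isotypic component
$V_{(\sigma)}$ by the scalar
\[b_\sigma=q^{C_V-C_\sigma+2(\rho_n,\sigma)}.
\]

Let $u=q^{2\ell}$ and $j=(\omega,\sigma)$. By \eqref{Verma} and
\eqref{hexagon}, $\B$ acts on $X_\ell\otimes V$ as
$(1\otimes K_{-\ell\omega})B_u(1\otimes K_{-\ell\omega})$. It preserves the
$\sigma$-isotypic component $E$ of $\PP^+_u\otimes V$. This is a finite
dimensional space, independent of $u$ and graded by the degree $k\geq0$ in the
first factor. Its part of degree zero is $V_{(\sigma)}$. On $E$ we have
\[u^j\B=u^{k/2}B_u\,u^{k/2}\longrightarrow T|_{V_{(\sigma)}}\oplus0\qquad
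(u\rightarrow0).
\]

On the other hand, $X_\ell\otimes V$ is filtered by the generalized Verma
modules induced from the $\C_\ell\otimes V_{(\sigma')}$. Such a module
contributes to $E$ only if $\sigma'=\sigma$, in which case it contributes
$V_{(\sigma)}$, or if $(\omega,\sigma')\leq j-1$. By \eqref{ribbon}, $\B$ acts
on it by $u^{-(\omega,\sigma')}b_{\sigma'}$. So $u^j\B|_E$ is block triangular,
with one scalar block $b_\sigma$ of size $\dim V_{(\sigma)}$ and with all other
eigenvalues tending to zero. Its limit therefore has the eigenvalue $b_\sigma$
with multiplicity $\dim V_{(\sigma)}$, and is annihilated by a polynomial
$(x-b_\sigma)x^m$. Hence $T=b_\sigma$ on $V_{(\sigma)}$.
\end{proof}

For the radial parts we let the deformation parameter vary, and we write it as
$e^{-\hbar}$. Choose $d$ with $d(P,P)\subset\mathbb Z$ and put
$\F=\C(e^{-\hbar/d})$. Let $\mathcal O\subset\F$ be the local ring of functions
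which are regular at $\hbar=s$. Since $q$ is not a root of unity, the modules
$V$, $\tau$ and $N_\tau$, their isotypic decompositions, the algebras $\HH_F$
and the elements $\Omega_{V,f}$ are defined over $\F$ and over $\mathcal O$,
compatibly with specialization at $\hbar=s$. Lemma \ref{span} holds over both
rings, with the same proof.

We call $y\in\U_\F$ {\it entire} if it is a combination of monomials in the
generators with coefficients in $\C[e^{\pm\hbar/d}]$. An element of
$\U_{\mathcal O}$ becomes entire after multiplication by a unit of $\mathcal O$.
We consider the Gaussian
\[g_\hbar(Y)=(4\pi\hbar)^{-n/2}e^{-(Y,Y)/4\hbar}.
\]

\begin{prop}\label{radial}
Let $y\in\U_\F^K$ be entire.

{\bf (i)} There is a difference operator
\[(\mathcal L_y\psi)(Y)=\sum_{\eta\in P}a_\eta(\hbar,Y)\,\psi(Y-\hbar\eta)
\]
with finitely many terms such that $\tr_{V'}(ye^Y)=(\mathcal L_y\ch_{V'})(Y)$
for all finite dimensional $V'$. Each $a_\eta$ is a Laurent polynomial in
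$e^{\hbar/d}$ and the $e^{(\alpha_i,Y)}$, divided by a product of factors
$1-e^{c\hbar}$ and $1-e^{(\beta,Y)+c'\hbar}$. Here $c\neq0$ and $c'$ are
rational, and $\beta$ is a nonzero sum of positive roots.

{\bf (ii)} If $y=\Omega_{V,f}$ with $f$ commuting with $\K_\F$, then
\[(\mathcal L_yg_\hbar)(Y)=e^{-\hbar C_V}\tr_V(fe^{-Y})\,g_\hbar(Y).
\]
\end{prop}
The proof is given in the appendix.

\section{An inversion formula for $q=1$}

We use Harish-Chandra's Plancherel theorem in the following form, see
\cite{HC} and \cite[Ch. XIII]{Kn}. The Plancherel measure $\mu$ is carried by
the representations $\pi(\delta,\nu)=\mathrm{Ind}_Q^G(\delta\otimes e^\nu)$,
where $Q=MAN$ is a cuspidal parabolic subgroup, $\delta$ is in the discrete
series of $M$ and $\nu\in i\mathfrak a^*$. It has a polynomially bounded density
with respect to $d\nu$. A given $K$-type occurs for only finitely many
conjugacy classes of pairs $(M,\delta)$. The density depends on $\delta$ only
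through its infinitesimal character and its central character. We call the
finite set of the $\pi(\delta,\nu)$ with these two characters and $\nu$ fixed a
{\it packet}. The infinitesimal character of $\pi$ is denoted by
$\xi_\pi\in\mathfrak h/W$. On the support of $\mu$ we have
$\overline{\xi_\pi}\in W\xi_\pi$, because the Cartan involution is inner.

Let $x\mapsto x^\dagger$ be the antiholomorphic anti-involution of $G_\C$ which
inverts the compact form $G_u\supset K$, and put
\[S=\exp(i\kk_0\oplus\mathfrak p_0)\simeq G_\C/G_u,\qquad
S_0=\exp\mathfrak p_0\subset S\cap G.
\]
Both $S$ and $G$ are totally real submanifolds of $G_\C$ of maximal dimension.
The Taylor series of a smooth function on either of them is thus a formal
holomorphic function on $G_\C$. In particular $U(\g)$, viewed as the algebra of
holomorphic left invariant differential operators, acts on $C^\infty(S)$. For a
function $\psi$ on $S$ which is invariant under conjugation by $G_u$, we write
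$\psi(Y)=\psi(e^Y)$ for $Y\in\hR$, and
\[\widetilde\psi(\xi)=\frac1{\varpi(\xi)}\int_{\hR}\psi(Y)D(-Y)e^{-(\xi,Y)}\,dY.
\]
The Gaussian $g_s$ is such a function. By the Weyl denominator formula,
$\widetilde{g}_s$ is the weight
\begin{equation}\label{weight}
w_q(\xi)=q^{-(\xi,\xi)-(\rho,\rho)}\frac{D(2s\xi)}{\varpi(\xi)}
\end{equation}
which appears in \eqref{intro}.

\begin{prop}\label{classical}
The Haar measure on $G$ can be normalized so that the following holds. Let
$\tau\in\widehat K$ and $y\in U(\g)^K$. Let $\psi$ be either an invariant
function in $C_c^\infty(S)$ or the Gaussian $g_s$. Then
\[\int_{\widehat G}\tr(y|\pi^\tau)\,\widetilde\psi(\xi_\pi)\,d\mu(\pi)=
\frac1{|W_c|}\int_{\hR}(y\psi)(e^Y)\ch_\tau(-Y)D_c(Y)^2\,dY.
\]
\end{prop}
\begin{proof}
All constants that we suppress are positive and depend only on the
normalization of invariant measures.

Call an $\End(\tau)$-valued smooth function spherical on $G$ if
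$\Phi(k_1gk_2)=\tau(k_1)\Phi(g)\tau(k_2)$ for $k_1,k_2\in K$, and spherical on
$S$ if $\Phi(\kappa x\kappa^\dagger)=\tau(\kappa)\Phi(x)\tau(\kappa^\dagger)$
for $\kappa\in K_\C$. By the Cartan decomposition $G=KS_0$ and the Mostow
decomposition $S\simeq K_\C\times_KS_0$, both kinds correspond bijectively to
the $K$-equivariant functions on $S_0$. This is Flensted-Jensen's duality
\cite{FJ}. Corresponding functions have the same formal holomorphic extension
at each point of $S_0$, since both extensions are right $\kk$-equivariant and
they agree along $S_0$. Hence the correspondence commutes with $U(\g)^K$.

It is also compatible with integration. The invariant measures on $G$ and $S$
are restrictions of the bi-invariant holomorphic volume form. At $p\in S_0$,
the directions transverse to $S_0$ are $pH$ ($H\in\kk_0$) in $G$, and $Hp+pH$
($H\in i\kk_0$) in $S$. Moreover $Hp-pH$ lies in the complexified tangent space
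of $S_0$. So the measure on $S$ is, up to a constant, $d\kappa\,dp$, where $dp$
is the invariant measure on $S_0\simeq G/K$.

Let $\psi$ have compact support. The function
\[\Phi(x)=\int_{K_\C}\psi(\kappa x\kappa^\dagger)\,
\tau(\kappa^\dagger\kappa)^{-1}d\kappa
\]
is spherical on $S$, and corresponds to a compactly supported spherical
function on $G$. The operator $y$ commutes with
$x\mapsto\kappa x\kappa^\dagger$. Polar coordinates on $K_\C/K$ therefore show
that $\tr(y\Phi)(1)$ is a constant times the right hand side of the desired
formula.

For $\pi\in\widehat G$, let $b_j:\tau\rightarrow\pi$ be isometric embeddings
which split the $\tau$-isotypic component orthogonally, and put
$\phi_\pi(g)=\sum_jb_j^*\pi(y)\pi(g)b_j$. This function is spherical, it has
infinitesimal character $\xi_\pi$, and
$\tr\phi_\pi(1)=\dim\tau\cdot\tr(y|\pi^\tau)$. Fourier inversion for
$\tr(y\Phi)$, Schur orthogonality on $K$ and integration by parts give
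\[\tr(y\Phi)(1)=\frac1{\dim\tau}\int_{\widehat G}\int_G
\tr\bigl(\Phi(g)\phi_\pi(g^{-1})\bigr)\,dg\,d\mu(\pi).
\]
Transfer $\phi_\pi$ to $S$. Up to a constant, the inner integral unfolds to
$\int_S\psi(x)\tr\phi_\pi(x^{-1})\,dx$. Here we may replace $\tr\phi_\pi$ by
its average under conjugation by $G_u$. The product of this average with $D$ is
a $W$-anti-invariant joint eigenfunction of the $W$-invariant constant
coefficient operators on $\hR$. Such eigenfunctions form a one dimensional
space, so the average equals
\[\tr\phi_\pi(1)\,\frac{\varpi(\rho)}{\varpi(\xi_\pi)}\,
\frac{\sum_{w\in W}\det(w)e^{(w\xi_\pi,Y)}}{D(Y)},
\]
extended by continuity to singular $\xi_\pi$. In polar coordinates on $S$, with
Jacobian $D(Y)^2$, the inner integral becomes a constant times
$\tr\phi_\pi(1)\,\widetilde\psi(\xi_\pi)$. This proves the formula for compact
support.

For $g_s$ we apply it to $g_s(Y)\theta(|Y|-t)$, with $\theta$ a smooth step
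function, and let $t\rightarrow\infty$. All $U(\g)$-derivatives of these
functions are $O(e^{C|Y|}g_s(Y))$, uniformly in $t$. So their transforms
decrease rapidly for bounded $\mathrm{Re}(\xi)$, uniformly in $t$, and
dominated convergence applies on both sides.
\end{proof}

We keep this normalization of $\mu$ from now on.

\begin{rema}
For central $y$ and heat kernels, a formula of this kind is the identity term
in the orbital integral formula of Bismut and Shen \cite{BS}. We need the
noncentral elements in order to distinguish representations which have the same
infinitesimal character.
\end{rema}

\section{The $q$-deformation of a Harish-Chandra module}

By \cite{D} there is an algebra isomorphism $\varphi$ from the $\hbar$-adic
quantized enveloping algebra onto $U(\g)[[\hbar]]$ which is the identity modulo
$\hbar$ and on $\mathfrak h$. The same is true for $\kk$. Since
$H^1(\kk,\mathfrak h;U(\g))=0$, we may compose $\varphi$ with an inner
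automorphism so that it extends the isomorphism for $\kk$. Thus
\begin{equation}\label{expansion}
\varphi(y)=\sum_{k\geq0}\hbar^ky_k,\qquad y_k\in U(\g)^K,
\end{equation}
for every entire $y\in\U_\F^K$.

Let $\MM$ be the field of meromorphic functions of $\hbar\in\C$, and let $\LL$
be an algebraic closure of $\C((\hbar))$. Then $\F\subset\MM\subset\LL$. Let
$\pi$ be an admissible $(\g,K)$-module. The algebra $\U_\F$ acts on
$\pi[[\hbar]][\hbar^{-1}]$ through $\varphi$, and the $\K_\F$-finite vectors
form the submodule $\pi\otimes\C((\hbar))$. Extending scalars gives an exact
functor $\pi\mapsto\pi_\LL$ to admissible $(\U_\LL,K)$-modules, which preserves
$K$-multiplicities. It takes inequivalent irreducible modules to inequivalent
irreducible modules. Indeed, by the density theorem, the monomials in the
$E_i,F_i$, compressed to finitely many $K$-types, span the full product of
matrix algebras already modulo $\hbar$. We put
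\[\Theta^\tau_\pi(y)=\tr(y|\pi_\LL^\tau)\in\C((\hbar)),\qquad y\in\U_\F^K.
\]
For entire $y$ this is $\sum_k\hbar^k\tr(y_k|\pi^\tau)$.

We first sum these series for the principal series $I(\zeta,\nu)$ induced from
a minimal parabolic subgroup $M_0A_0N_0$. Here $\zeta\in\widehat{M_0}$ and
$\nu\in\mathfrak a_{0,\C}^*$.

\begin{lem}\label{principal}
Let $y\in\U_\F^K$ be entire, and fix $\tau$ and $\zeta$. Then
\[\Theta^\tau_{I(\zeta,\nu)}(y)=\sum_\eta p_\eta(\hbar,\nu)\,e^{\hbar(\eta,\nu)}
\qquad(\nu\in\mathfrak a_{0,\C}^*),
\]
where the sum is finite. Each $p_\eta$ is a polynomial in $\nu$ whose
coefficients lie in $\MM$ and have poles only on the imaginary axis.
\end{lem}
\begin{proof}
Let $V_\lambda$ have highest weight $\lambda$. Then $\Theta^\tau_{V_\lambda}(y)$
is the coefficient of $e^{(\tau+\rho_c,Y)}$ in $D_c(Y)\tr_{V_\lambda}(ye^Y)$.
Insert Proposition \ref{radial}(i) and Weyl's character formula, and expand
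the denominators in the $e^{-(\beta,Y)}$. We obtain a finite combination of
terms $e^{\hbar(\eta,\lambda)}\mathsf p(w\lambda+\gamma_0)$, with $w\in W$ and
with weighted partition functions
\[\mathsf p(\gamma)=\sum_{m_j\geq0,\ \sum m_j\beta_j=\gamma}
e^{\hbar\sum c_jm_j},\qquad c_j\in\mathbb Q.
\]
For such a function the lattice is a finite union of subsets, on each of which
$\mathsf p$ is a finite sum of polynomials in $\gamma$ times exponentials
$e^{\hbar(\eta,\gamma)}$. The coefficients lie in the ring generated over
$\mathbb Q$ by the $e^{c\hbar}$ and $(1-e^{c\hbar})^{-1}$, with $c\neq0$
rational. This is the summation theorem for Presburger functions, see
\cite[\S4]{CL}.

By \cite[\S8.5]{W} there is a Zariski dense set of $\nu$, a translate of the
semigroup of spherical highest weights, for which $I(\zeta,\nu)$ has a finite
dimensional subquotient $V_\lambda$ with the same $\tau$-multiplicity. On this
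set $\lambda$ is an affine function of $\nu$. One of the finitely many subsets
found above meets it in a Zariski dense set, and there a formula of the
required form holds. Each coefficient of $\hbar^k$ on either side is a
polynomial in $\nu$, so the formula holds for all $\nu$.
\end{proof}

Every irreducible $\pi$ is a subquotient of some $I(\zeta,\nu)$, and only
finitely many $\zeta$ are involved if $\pi^\tau\neq0$. We apply the lemma to
the powers of $y$, and use the maximum principle at the removable singularity
$\hbar=0$. This gives the following statement.

\begin{cor}\label{roots}
Let $y\in\U_\F^K$ be entire and let $\tau\in\widehat K$. There are a connected
open neighbourhood $\mathcal N\subset\C$ of $[0,s]$ and a constant $C$ with the
following property. For every irreducible $\pi$, the eigenvalues of $y$ on
$\pi_\LL^\tau$ are roots of a monic polynomial over $\MM$ of degree at most
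$C$, whose coefficients are holomorphic on $\mathcal N$ and bounded there by
$Ce^{C|\xi_\pi|}$.
\end{cor}

Let $\mathcal R\subset\C((\hbar))$ be the integral closure of the ring of those
functions in $\MM$ which are regular at $s$. An element of $\mathcal R$ is
algebraic over $\MM$, hence convergent. We continue it along $(0,s)$, passing
just above its singular points, and take its limit at $s$. This defines a ring
homomorphism $\mathrm{ev}:\mathcal R\rightarrow\C$. By Corollary \ref{roots},
$\Theta_\pi^\tau(y)\in\mathcal R$ for all $y\in\U_{\mathcal O}^K$.

\begin{prop}\label{deform}
For every irreducible $(\g,K)$-module $\pi$ there is a semisimple admissible
$(\U,K)$-module $\pi_q$, unique up to isomorphism, such that
\[\tr\bigl(y|_{\hbar=s}\,\big|\,\pi_q^\tau\bigr)=\mathrm{ev}\,\Theta^\tau_\pi(y),
\qquad y\in\U_{\mathcal O}^K,\ \tau\in\widehat K.
\]
It has the same $K$-multiplicities as $\pi$, and $Z$ acts on it by
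$\chi_{\xi_\pi}$. For fixed $\pi$ it is irreducible for all $q$ outside a
countable set.
\end{prop}
\begin{proof}
The trace of an element of $\HH_{F,\mathcal O}$ on $\pi_\LL^F$ is the sum of the
traces of its diagonal blocks. By Lemma \ref{span} it lies in $\mathcal R$.
Applying $\mathrm{ev}$ gives a trace on $\HH_F$ which takes the value
$m=\dim\pi^F$ at $1$ and satisfies the trace identities of $m\times m$
matrices. A functional with these properties is the trace of a unique
semisimple $m$-dimensional module \cite{P}. By uniqueness, these modules are
compatible with inclusions $F\subset F'$. So the multiplicity $m_X$ of $X^F$,
for an irreducible $X$, does not depend on $F$ once $X^F\neq0$. We put
$\pi_q=\bigoplus_XX^{\oplus m_X}$.

The case $y=1$ gives the $K$-multiplicities. The central element
$\varphi(\Omega_V)$ acts on $\pi_\LL$ by $\ch_V(2\hbar\xi_\pi)$, since it does
so for finite dimensional $\pi$. This gives the action of $Z$.

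Finally, choose $a_1,\ldots,a_{m^2}\in\HH_{F,\F}$ which span $\End(\pi^F_\LL)$.
Then $\det(\tr a_ia_j)$ is nonzero and algebraic over $\MM$. For $s$ outside a
discrete set the $a_i$ are defined over $\mathcal O$ and this determinant has a
nonzero value, so that $\pi_q^F$ is irreducible or zero. There are countably
many $F$.
\end{proof}

The next lemma expresses that $\pi\mapsto\pi_q$ wraps the continuous parameters
around a torus.

\begin{lem}\label{finite}
Fix $\tau$ and a character $\chi$ of $Z$. Among the irreducible summands of all
the $\pi_q$, only finitely many isomorphism classes contain $\tau$ and have
central character $\chi$.
\end{lem}
\begin{proof}
Fix $\zeta$. Let $E(\nu)$ be the sum of the semisimple $\HH_\tau$-modules
$\pi_q^\tau$, where $\pi$ runs through the composition factors of
$I(\zeta,\nu)$. By Lemma \ref{principal} its character is holomorphic in $\nu$.
Its central character $\chi(\nu)$ is periodic under a lattice
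$\Lambda\subset i\mathfrak a_0^*$ of rank $r$, and takes each value on finitely
many cosets of $\Lambda$. So it suffices to show that $E(\nu)$ is periodic under
a sublattice of finite index.

Filter $\U$ by the number of letters $E_0,F_0$. By the
Poincar\'e-Birkhoff-Witt theorem, the $m$-th piece of $N_\tau$ has the
character of $\bigoplus_{j\leq m}S^j(\mathfrak p)\otimes\tau$. The algebra
$S(\mathfrak p)$ is free over a polynomial ring in $r$ invariants, with finite
$K$-multiplicities in the quotient \cite{KR}. Hence the $m$-th piece of
$\HH_\tau$ has dimension $O(m^r)$.

Choose $z_1,\ldots,z_r\in Z$ such that the functions $\chi(\nu)(z_j)$ are
algebraically independent, and put $Z_0=\C[z_1,\ldots,z_r]$. By the growth
estimate, $\HH_\tau$ has finite rank over $Z_0$. So there is a finitely
generated $Z_0$-submodule which contains a nonzero $Z_0$-multiple of each
element of a countable basis of $\HH_\tau$. For almost all $\nu$ none of the
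multipliers is killed by $\chi(\nu)$, and then $\HH_\tau/\ker\chi(\nu)\HH_\tau$
is finite dimensional.

For such $\nu$ and $\gamma\in\Lambda$, the modules $E(\nu+k\gamma)$ with
$k\in\mathbb Z$ fall into finitely many isomorphism classes. Hence there are
$k\neq k'$ such that $E(\nu+k\gamma)\simeq E(\nu+k'\gamma)$ on a set of $\nu$ of
positive measure. By holomorphy, $(k-k')\gamma$ is a period.
\end{proof}

To continue an integral over $\widehat G$ in $\hbar$, we must exclude branch
points which move with $\nu$. It is enough to do so for sums over packets.

\begin{lem}\label{packet}
Let $y,\tau$ and $\mathcal N$ be as in Corollary \ref{roots}. For $\mu$-almost
every packet $\Pi$, the series $\sum_{\pi\in\Pi}\Theta_\pi^\tau(y)$ is the
Taylor series of a holomorphic function on $\mathcal N$. This function is
bounded by $C'e^{C'|\xi_\pi|}$, with $C'$ independent of $\Pi$.
\end{lem}
\begin{proof}
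By Corollary \ref{roots} it suffices to show that the sum lies in $\MM$, that
is, that it is fixed by every automorphism $\gamma$ of $\LL$ over $\MM$. Such
an automorphism acts on $(\U_\LL,K)$-modules by twisting. It preserves
irreducibility and $K$-multiplicities.

Let $\pi=\pi(\delta,\nu)$. Choose a minimal principal series $J$ of $M$ with
subquotient $\delta$. Then $I=\mathrm{Ind}_Q^G(J\otimes e^\nu)$ is a minimal
principal series of $G$. For almost all $\nu$, the modules
$\mathrm{Ind}_Q^G(\delta'\otimes e^\nu)$, with $\delta'$ a composition factor
of $J$, are irreducible \cite{SpV}, and the members of the packet of $\pi$ are
pairwise inequivalent. By Lemma \ref{principal}, $\gamma$ fixes the character
of $I_\LL$. By linear independence of characters it permutes the composition
factors. So $\gamma$ maps $\pi_\LL$ to $\pi'_\LL$, where
$\pi'=\mathrm{Ind}_Q^G(\delta'\otimes e^\nu)$ has the same $K$-multiplicities
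as $\pi$, and $\delta'$ has the same infinitesimal and central character as
$\delta$.

An irreducible module with the same lowest $K$-types as $\pi(\delta,\nu)$ is a
subquotient of $\pi(\delta,\nu')$ for some complex $\nu'$, see
\cite[Ch. 6]{Vo}. Comparing the lengths of the real parts of $\xi_{\pi'}$ and
$\xi_\pi$ gives $\mathrm{Re}(\nu')=0$. So $\pi'$ is tempered. By Frobenius
reciprocity the exponents of $\delta'\otimes e^\nu$ are exponents of $\pi'$, so
$\delta'$ is tempered as well. Its infinitesimal character is real and regular,
and $M$ has a compact Cartan subgroup. Hence $\delta'$ belongs to the discrete
series. Thus $\gamma$ permutes the packet.
\end{proof}

\section{The Plancherel theorem for $0<q<1$}

In integrals over $\widehat G$ we now take the sum over each packet first. The
functions of Lemma \ref{packet} are locally bounded in $\nu$, and their Taylor
coefficients are polynomials in $\nu$. By Vitali's theorem their values at
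$\hbar=s$ are continuous in $\nu$ on the set of full measure where they are
defined.

Let $\Irr$ be the set of classes of irreducible admissible $(\U,K)$-modules,
with the Borel structure generated by the functions $X\mapsto\tr(y|X^\tau)$.
Let $\Irr_\tau$ be the subset where $X^\tau\neq0$. With $w_q$ as in
\eqref{weight}, we define
\begin{equation}\label{muq}
\mu_q(\mathcal E)=\int_{\widehat G}\ \sum_{X\in\mathcal E}[\pi_q:X]\ 
w_q(\xi_\pi)\,d\mu(\pi).
\end{equation}
This is a finite signed measure on each $\Irr_\tau$. We also need the positive
constant
\[t_q(\tau)=q^{-(\tau+\rho_c,\tau+\rho_c)-(\rho_c,\rho_c)}\,
D_c\bigl(2s(\tau+\rho_c)\bigr).
\]

\begin{thm}\label{main}
Let $0<q<1$ and $\tau\in\widehat K$.

{\bf (i)} For all $y\in\U^K$,
\[t_q(\tau)\,\langle ye_\tau,e_\tau\rangle=
\int_{\widehat G}\tr(y|\pi_q^\tau)\,w_q(\xi_\pi)\,d\mu(\pi).
\]

{\bf (ii)} The measure $\mu_q$ is positive and is carried by the unitary modules.

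{\bf (iii)} The assignment $xe_\tau\mapsto t_q(\tau)^{-1/2}\,(x|_{X^\tau})_X$
for $x\in\U$ extends to a unitary isomorphism
\[L_q^2(\tau)\simeq\int_{\Irr}^\oplus\Hom_\C\bigl(X^\tau,\overline X\,\bigr)\,
d\mu_q(X),
\]
which intertwines the actions of $\U$. Here $\overline X$ is the Hilbert space
completion of $X$, and the fibres carry the Hilbert-Schmidt norm.
\end{thm}
\begin{proof}
{\bf (i)} Both sides depend only on the image of $y$ in $\HH_\tau$. By Lemma
\ref{span} we may take $y=\Omega_{V,f}$ with $f\in\End_\K(V)$. We lift $f$ to
$\mathcal O$ in such a way that $y$ is entire. We keep $s$ fixed and compare
the two functions
\begin{equation*}
\begin{split}
J_1(\hbar)&=\int_{\widehat G}\Theta^\tau_\pi(y)(\hbar)\,w_q(\xi_\pi)\,d\mu(\pi),\\
J_2(\hbar)&=\frac1{|W_c|}\int_{\hR+i\epsilon\rho}
(\mathcal L_yg_s)(Y)\ch_\tau(-Y)D_c(Y)^2\,dY.
\end{split}
\end{equation*}
Here $\epsilon>0$ is such that $\epsilon(\beta,\rho)<\pi$ for all $\beta$ in
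the denominators of $\mathcal L_y$. The operator $\mathcal L_y$ depends on
$\hbar$, whereas $w_q$ and $g_s$ do not. By Lemma \ref{packet} and the Gaussian
decay of $w_q$, the function $J_1$ is holomorphic near $[0,s]$. For $\hbar$ near
$[0,s]$, the factors $1-e^{(\beta,Y)+c'\hbar}$ are bounded away from zero on the
contour. So $J_2$ is holomorphic near $[0,s]$, except possibly for a pole at
$0$.

Expand $\mathcal L_y=\sum_k\hbar^kL_k$. Each $L_k$ is a differential operator
whose coefficients are rational in $e^Y$, with poles only where
$e^{(\beta,Y)}=1$ for one of the above $\beta$. Put $y_k=0$ for $k<0$. By
\eqref{expansion} and Proposition \ref{radial}(i),
\begin{equation}\label{match}
(L_k\psi)(Y)=(y_k\psi)(e^Y)
\end{equation}
if $\psi$ is a linear combination of characters. At a regular $Y\in\hR$ the
fundamental characters are local coordinates. Every finite jet of an invariant
function on $S$ at $e^Y$ is therefore the jet of such a linear combination.
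Hence \eqref{match} holds for $\psi=g_s$ and generic $Y\in\hR$.

In particular $L_kg_s$ extends smoothly to $\hR$. For generic $Y\in\hR$ the
meromorphic function $z\mapsto(L_kg_s)(Y+z\rho)$ thus has no poles in the strip
$0\leq\mathrm{Im}(z)\leq\epsilon$. So in the $k$-th Laurent coefficient of
$J_2$ we may move the contour to $\hR$. By Proposition \ref{classical} this
coefficient equals $\int\tr(y_k|\pi^\tau)\,w_q(\xi_\pi)\,d\mu(\pi)$, which is
the $k$-th coefficient of $J_1$. We conclude that $J_1(s)=J_2(s)$.

Now $J_1(s)$ is the right hand side of (i). At $\hbar=s$ the step of the
difference operator matches the Gaussian, and Proposition \ref{radial}(ii)
gives
\[J_2(s)=\frac{q^{C_V}}{|W_c|}\sum_\sigma f_\sigma\int_{\hR}
\ch_\sigma(-Y)\ch_\tau(-Y)D_c(Y)^2g_s(Y)\,dY.
\]
We have $\int e^{(\lambda,Y)}g_s(Y)dY=e^{s(\lambda,\lambda)}$. By Weyl's
character formula for $K$, the last integral divided by $|W_c|$ is therefore
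\[\sum_{w\in W_c}\det(w)\,e^{s|\tau+\rho_c+w(\sigma+\rho_c)|^2}=
t_q(\tau)\,q^{-C_\sigma}\ch_\sigma\bigl(2s(\tau+\rho_c)\bigr).
\]
By Proposition \ref{vacuum}, $J_2(s)=t_q(\tau)\langle ye_\tau,e_\tau\rangle$.

{\bf (ii)} For $\pi$ in the support of $\mu$ with $\pi^\tau\neq0$, the real
part of $\xi_\pi$ is bounded and $\overline{\xi_\pi}\in W\xi_\pi$. So the
characters $\chi_{\xi_\pi}$ lie in a compact set $\Sigma$ of $*$-characters of
$Z$. By the Stone-Weierstrass theorem, the image of $Z$ is dense in
$C(\Sigma)$. Let $m$ be the image on $\Sigma$ of the total variation of $\mu_q$
on $\Irr_\tau$. By Lemma \ref{finite}, $\mu_q$ disintegrates over $m$ into
finitely supported signed measures, with weights $c(X)$. Thus (i) reads
\[t_q(\tau)\langle ye_\tau,e_\tau\rangle=\int_\Sigma T_\chi(y)\,dm(\chi),\qquad
T_\chi(y)=\sum_Xc(X)\tr(y|X^\tau),
\]
where $X$ runs through finitely many modules with central character $\chi$.

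For $x\in\U$, the component of $xn_\tau$ in $N_\tau^\tau$ is of the form
$x^\natural n_\tau$ with $x^\natural\in\U^K$, by Lemma \ref{span}. For $z\in Z$
we find
\[0\leq t_q(\tau)\|zxe_\tau\|^2=\int_\Sigma|\chi(z)|^2\,
T_\chi\bigl((x^*x)^\natural\bigr)\,dm(\chi).
\]
Since $Z$ is dense in $C(\Sigma)$ and $\U$ has countable dimension, the
functional $x\mapsto T_\chi(x^\natural)$ is positive for almost all $\chi$. It
defines a unitary quotient $N_\chi$ of $N_\tau$. By the density theorem,
\[N_\chi^\tau\simeq\bigoplus_{c(X)\neq0}\End(X^\tau)
\]
as a $\U^K$-module. Decompose this space orthogonally into irreducible
submodules. They generate mutually orthogonal $\U$-submodules with sum
$N_\chi$. Each of these is irreducible, because a submodule which does not
contain $\tau$ is orthogonal to the generating subspace, and hence zero.
Therefore
\begin{equation}\label{fibre}
N_\chi\simeq\bigoplus_{c(X)\neq0}\Hom_\C(X^\tau,X),
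\end{equation}
and all these $X$ are unitary. The $X^\tau$ are then inequivalent irreducible
$*$-representations of $\U^K$, and positivity of $T_\chi$ forces $c(X)>0$.
Since $\tau$ is arbitrary, this proves (ii).

{\bf (iii)} For unitary $X$, the squared Hilbert-Schmidt norm of $x|_{X^\tau}$
is $\tr((x^*x)^\natural|X^\tau)$. So the map is an isometry by (i). Its image is
stable under $Z$, so the closure of the image is stable under
$L^\infty(\Sigma,m)$. By \eqref{fibre}, a countable subset of the image is total
in almost every fibre over $\Sigma$. Hence the image is dense.
\end{proof}

We say that $X\in\Irr$ belongs to the {\it discrete series} if it is an atom of
$\mu_q$, and we call $\mu_q(\{X\})$ its {\it formal degree}. These are the
modules which occur as direct summands in the decompositions (iii). Recall that
the formal degree of a discrete series representation $\pi$ of $G$ is
$c_G|\varpi(\xi_\pi)|$, with $c_G>0$ independent of $\pi$.

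\begin{cor}\label{discrete}
Let $0<q<1$.

{\bf (i)} If $\pi$ belongs to the discrete series of $G$, then $\pi_q$ is
unitary. The discrete series of $\U$ consists precisely of the irreducible
summands of these modules.

{\bf (ii)} For all $q$ outside a countable set, $\pi\mapsto\pi_q$ is a
bijection from the discrete series of $G$ onto that of $\U$. It preserves
$K$-multiplicities, and the formal degree of $\pi_q$ is
\[c_G\,q^{-(\xi_\pi,\xi_\pi)-(\rho,\rho)}\prod_{\alpha>0}
\bigl|q^{(\xi_\pi,\alpha)}-q^{-(\xi_\pi,\alpha)}\bigr|.
\]
\end{cor}
\begin{proof}
In a series $\pi(\delta,\nu)$ with $Q\neq G$, each character of $Z$ occurs for
only countably many $\nu$. So these series contribute no atoms to \eqref{muq}.
On the discrete series of $G$ the vector $\xi_\pi$ is real, so $w_q(\xi_\pi)>0$
and no cancellation occurs. This gives (i). For (ii) we use the last statement
of Proposition \ref{deform}, and the facts that the discrete series of $G$ is
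countable and that its members are distinguished by their $K$-types.
\end{proof}

\begin{rema}
It follows from Theorem \ref{main} that the Casimir elements $\Omega_V$ act on
$L^2_q(\tau)$ by bounded selfadjoint operators. Their joint spectral measure in
the vector $e_\tau$ is the image of
$t_q(\tau)^{-1}\dim(\pi^\tau)\,w_q(\xi_\pi)\,d\mu(\pi)$ under
$\pi\mapsto\chi_{\xi_\pi}$.
\end{rema}

\begin{rema}
Take $G=\mathrm{SU}(1,1)$ and $\tau$ trivial. The relevant part of
\eqref{intro} is the measure
$e^{s(1-\nu^2)/2}\sin(s\nu)\tanh(\pi\nu/2)\,d\nu$ on $\nu>0$. The Casimir
element of the two dimensional module acts by $2\cos\vartheta$, with
$\vartheta=s\nu$. So its spectral measure has the density
\[\frac{e^{s/2}}{s}\,\sin\vartheta\sum_{k\in\mathbb Z}
e^{-(\vartheta+2\pi k)^2/2s}\tanh\frac{\pi(\vartheta+2\pi k)}{2s}
\]
on $[0,\pi]$. The known form of this density for the quantum disc \cite{V} is
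the Al-Salam-Chihara weight
\[\frac{(q^2;q^2)_\infty^2}{2\pi}\left|
\frac{(e^{2i\vartheta};q^2)_\infty}{(qe^{i\vartheta};q^2)_\infty^2}\right|^2,
\qquad (a;q^2)_\infty=\prod_{j\geq0}(1-aq^{2j}).
\]
The interpretation of theta functions as periodized Gaussians in Askey-Wilson
theory, see \cite[\S5]{St}, thus applies to the Plancherel measure as well.
\end{rema}

\section{Appendix}

We prove Proposition \ref{radial}. The argument for (i) is the one used by
Etingof and Kirillov \cite{EK1}.

An element of weight zero is a combination of monomials $y_-y_+K_\eta$, where
$y_+$ is a word of weight $\beta$ in the $E_i$ and $y_-$ is a word of weight
$-\beta$ in the $F_i$. Reordering introduces only denominators of the form
$1-e^{c\hbar}$. If $\beta=0$, then $\tr_{V'}(K_\eta e^Y)=\ch_{V'}(Y-\hbar\eta)$.
If $\beta\neq0$, cyclicity of the trace gives
\[\bigl(1-e^{(\beta,Y-\hbar\eta)}\bigr)\tr_{V'}\bigl(y_-y_+K_\eta e^Y\bigr)=
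\tr_{V'}\bigl([y_-,y_+]K_\eta e^Y\bigr).
\]
The commutator is a combination of monomials with smaller $\beta$, so (i)
follows by induction.

This procedure preserves the class of $\beta+\eta$ in $P/2P$. By the form of
$R$, all monomials in $\Omega_{V,f}$ have $\eta\in\beta+2P$. So for
$y=\Omega_{V,f}$ only shifts with $\eta\in2P$ occur in $\mathcal L_y$.

After division by $g_\hbar$, the identity (ii) is meromorphic in $\hbar$. We
prove it for generic real $\hbar<0$. Let $\theta$ act on each $V'$ by
$e^{\hbar C_{V'}}$, and put
\[h(a)=\sum_{V'}\tr_{V'}(K_{2\rho})\tr_{V'}(aK_{2\rho}),\qquad
\Psi(a)=h(\theta aK_{-2\rho}),
\]
with the sum over all finite dimensional irreducible modules. All sums below
converge absolutely because of $\theta$. The functional $h$ is the right Haar
weight of the discrete quantum group $\bigoplus_{V'}\End(V')$, that is,
$(h\otimes\id)\Delta(a)=h(a)1$, see \cite{PW}. By \eqref{ribbon} we have
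$(\theta\otimes1)\B=e^{-\hbar C_V}\Delta(\theta)$ on $V'\otimes V$. For every
$f\in\End(V)$ of weight zero it follows that
\begin{equation}\label{slide}
\begin{split}
\Psi(\Omega_{V,f}e^Y)&=e^{-\hbar C_V}(h\otimes\tr_V)
\bigl(\Delta(\theta e^YK_{-2\rho})\,(1\otimes e^{-Y}f)\bigr)\\
&=e^{-\hbar C_V}\tr_V(fe^{-Y})\,\Psi(e^Y).
\end{split}
\end{equation}

Put $\psi(Y)=\Psi(e^Y)$, a positive function on $\hR$. Let $f$ be the projection
onto the lowest weight space of $V$, of weight $-\lambda$. Then
$\Omega_{V,f}=e^{-2\hbar(\rho,\lambda)}K_{2\lambda}$, and \eqref{slide} becomes
\[\psi(Y-2\hbar\lambda)=e^{(\lambda,Y)-\hbar(\lambda,\lambda)}\psi(Y).
\]
The Gaussian $g_\hbar$ satisfies the same equation. Since the dominant weights
generate $P$, the quotient $\psi/g_\hbar$ is periodic under $2\hbar P$.

Now let $y=\Omega_{V,f}$ be as in (ii). By (i), the left hand side of
\eqref{slide} is $(\mathcal L_y\psi)(Y)$. The operator $\mathcal L_y$ commutes
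with multiplication by the periodic function $\psi/g_\hbar$. Dividing
\eqref{slide} by this function gives (ii).

\end{document}
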